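\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C_\infty}
\newcommand{\Cper}{\mathbb C_\infty^{\mathrm{per}}}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}\quad}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}\ }

\title[Wilkie's conjecture in positive characteristic]{Wilkie's conjecture for the restricted periods of Drinfeld modules and Anderson motives}
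\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G09; 11J93, 14G22, 11U09}

\begin{document}

\begin{abstract}
We prove the analogue of Wilkie's conjecture for the valued field $\C$ expanded by the restricted periods of all Anderson $t$-motives. This structure defines the Drinfeld exponentials on discs, and the uniformisations of Drinfeld modular varieties of every rank on affinoids. On the transcendental part of a definable set, the number of points of degree at most $d$ and height at most $H$ is bounded by a polynomial in $d$ and $\log H$. The bound is uniform in families, and it is effective for existential formulas. The main input is a B\'ezout theorem for periods, polynomial in the degrees and heights of the equations, which needs no transversality hypothesis. The results hold in every positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
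\tableofcontents

\section{Introduction}

\head{Point counting over function fields}
By the theorem of Pila and Wilkie \cite{PW}, the transcendental part of a set definable in an $o$-minimal structure has $O_\varepsilon(H^\varepsilon)$ rational points of height at most $H$. Wilkie conjectured that a power of $\log H$ suffices for sets defined with the exponential function. This was proved for the restricted elementary functions in \cite{BN}, and in full in \cite{BNZ}. Both proofs depend on Khovanskii's B\'ezout theorem for Pfaffian functions.

Binyamini, Novikov and Saettone \cite{BNS} have brought the Pila--Zannier strategy to Drinfeld modules. They count with the rigid analytic theorem of Binyamini and Kato \cite{BK}, whose bound has the shape $H^\varepsilon$. They point out in \cite[\S3.2]{BNS} that this theorem is ineffective, and they suggest looking for a function field version of Binyamini's polylogarithmic counting on foliations \cite{Bin}. The obstacle is that a differential equation in characteristic $p$ does not see $p$-th powers, so neither Rolle's theorem nor the usual multiplicity estimates apply. We show that the Frobenius difference equations satisfied by periods give a B\'ezout theorem instead, and we deduce Wilkie's conjecture from it.

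\head{Main results}
Let $F=\F_q(T)$ and $\varpi=1/T$, and let $\OO$ be the valuation ring of $\C$. For $r\ge1$, $n\ge0$ and $b=(B_0,\dots,B_n)\in\Mat_r(\OO)^{n+1}$, consider the \emph{Frobenius product}
\[
\Pi_{r,n}(b)=\prod_{i\ge0}\Bigl(I+\varpi^{q^i}\sum_{j=0}^n(\varpi^{q^i}T)^jB_j^{(i)}\Bigr).
\]
The factors are ordered from left to right, and $B^{(i)}$ is obtained by raising the entries of $B$ to the power $q^i$. Let $\Cper$ be the valued field $\C$ expanded by the graphs of all the $\Pi_{r,n}$. By Proposition~\ref{p:examples}, existential formulas in $\Cper$ define:
\begin{itemize}
\item the period matrices of rigid analytically trivial Anderson $t$-motives, in bounded families;
\item the exponential of any Drinfeld module, on any disc;
\item the coefficient forms of any rank, on affinoids of Drinfeld's space $\Omega^r$, and in particular the $j$-function on affinoids.
\end{itemize}

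For $X\subset\C^l$, let $X^{\mathrm{alg}}$ be the set of $a\in X$ such that $X$ contains, near $a$, an analytic branch at $a$ of an algebraic variety of positive dimension. Put $X^{\mathrm{tran}}=X-X^{\mathrm{alg}}$. Let $X(d,H)$ be the set of $a\in X$ with $[F(a):F]\le d$ whose coordinates have absolute multiplicative Weil height at most $H$.

\begin{mainthm}\label{A}
Let $(X_c)$ be a family of subsets of $\C^l$ definable in $\Cper$. There are constants $C$ and $\kappa$ such that, for all parameters $c$, all $d\ge1$ and all $H\ge q$,
\[
\#X_c^{\mathrm{tran}}(d,H)\le C\,(d\log_qH)^\kappa .
\]
If the family is given by an existential formula, then $C$ and $\kappa$ can be computed from $q$ and the formula.
\end{mainthm}

The parameters are arbitrary elements of $\C$. The counted points need not lie in a common local field, since $F_\infty$ has infinitely many extensions of degree $p$.

Let $k=\overline{\F}_q$. An algebraic set has \emph{complexity at most $D$} if it is defined by polynomials over $k$, in $\varpi$ and the coordinates, of total degree at most $D$. Thus $D$ bounds both degrees and logarithmic heights. Fix $r$, $n$ and $s\ge(n+1)r^2$. We regard $\Pi=\Pi_{r,n}$ as a function on $\OO^s$ which ignores the additional coordinates. A block diagonal choice of $b$ evaluates several products at once, so one product is enough.

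\begin{mainthm}\label{B}
Let $V\subset\A^s\times\Mat_r\times\A^m$ have complexity at most $D$, where $D\ge2$, and let $c\in\C^m$. Then the analytic set
\begin{equation}\label{e:S}
S=\{b\in\OO^s:(b,\Pi(b),c)\in V\}
\end{equation}
has at most $D^\kappa$ irreducible components. The exponent $\kappa$ is computable from $q,r,n,s,m$.
\end{mainthm}

Applications of the Pila--Zannier strategy require a count in blocks. Theorem~\ref{A} follows from such a statement.

\begin{mainthm}\label{C}
Let $S$ be as in \eqref{e:S}, let $\pi\colon\A^s\to\A^l$ be a coordinate projection, and let $d\ge1$ and $H\ge q$. There is a collection of equidimensional algebraic sets $Y\subset\A^l$, whose number and complexities are at most $(Dd\log_qH)^\kappa$, with the following property. If $b\in S$ and $\pi(b)\in\C^l(d,H)$, then some $Y$ in the collection contains $\pi(b)$, and the image of every neighbourhood of $b$ in $S$ contains a branch of $Y$ at $\pi(b)$. The exponent $\kappa$ is computable from $q,r,n,s,m$.
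\end{mainthm}

In particular, the count in the Manin--Mumford proof of \cite{BNS} becomes effective and polylogarithmic, and so does the count on the bounded charts of their Andr\'e--Oort proof. Their cuspidal charts are not covered by our results.

\head{Organization}
Section~2 introduces the Frobenius products and expresses periods through them. It then collects estimates from elimination theory and rigid geometry, and describes the varieties that are stable under the Frobenius equation. Section~3 has three parts. The first proves a multiplicity estimate, the second proves Theorem~\ref{B}, and the third deduces Theorems~\ref{C} and~\ref{A}.

\head{Comparison with the classical strategy}
The graph of $\Pi$ is a leaf of a foliation, whose other leaves are its right translates. In characteristic zero, a variety that is everywhere tangent to the leaves meets them in positive dimension. Here it may instead meet them in isolated points of large inseparable multiplicity, and our first task is to bound this multiplicity. We replace $T$ by a variable $t$, so that the Frobenius equation becomes available. We return to $t=T$ through the value $t=T^{1/q^j}$. That value is so inseparable that a matrix of small degree in $t$ cannot lose much rank there.

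The second task is to count solutions that lie extremely close to a non-isolated intersection with a nearby leaf. This difficulty also arises in characteristic zero \cite{GK}, and the bounds of \cite{Bin} depend on the distance to such intersections. We show that these solutions lie close to polynomially many subvarieties on which $\Pi$ has smaller transcendence degree. Near such a subvariety, the Frobenius equation expresses $\Pi$ through its restriction, up to an arbitrarily high power of the distance. This allows an induction on dimension.

\head{Earlier works}
Non-archimedean bounds of the shape $H^\varepsilon$ appear in \cite{CCL,CFL,Dem,BK}. Polynomial bounds over $\mathbb C(\!(t)\!)$ are proved in \cite{BCN}, from estimates in characteristic zero. The theorem of \cite{BK} is also the counting input in Saettone's Manin--Mumford theorem for Anderson modules \cite{Sae}. We know of no earlier polylogarithmic theorem in arbitrary dimension in positive characteristic.

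We borrow several ideas. Deformation in $t$ underlies the transcendence theory of \cite{ABP,Pap}. Pellarin \cite{Pel2} combined it with Frobenius twisting to obtain multiplicity estimates for Drinfeld quasi-modular forms. Stable ideals play a similar role in Mahler's method \cite{Nis}. Rigid analytic trivialisations are written as infinite products in \cite{KP}. The link between atypical intersections with leaves and a drop of the Galois group is the theme of \cite{BCFN} and, for the Drinfeld $j$-function, of \cite{BNS2}. Our counting step combines the finite projections of \cite{BN,BK} with Wilkie's use of Siegel's lemma \cite{Wil}.

\head{Future directions}
We leave two questions open. The first is whether Theorem~\ref{B} holds for equations of degree $D$ with arbitrary coefficients in $\C$. Our exponent depends on the number $m$ of free parameters. The second is whether Theorem~\ref{A} remains true after adjoining the expansions of modular forms on discs about the cusps.

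\head{Notation and conventions}
The characteristic is $p$, and $A=\F_q[T]$. The field $\C$ is the completed algebraic closure of $F_\infty=\F_q(\!(\varpi)\!)$, with $|T|=q$. We put $F'=k(T)$. Vectors and matrices carry the maximum norm. Distances to algebraic sets are truncated at $1$, and the distance to the empty set is $1$. Unless Zariski is specified, topological terms refer to the metric topology on $\C$-points. Algebraic and analytic sets are reduced.

For $D\ge2$, we write $\poly(D)$ for a quantity bounded by $D^\kappa$, with $\kappa$ computable from $q$, $r$, $n$ and the number of variables. Every construction below adds a bounded number of variables and is iterated a bounded number of times.

\section{Frobenius products}

\subsection{Periods}

\subsubsection{The Frobenius equation}
For a series $f$ in $t$ with coefficients in an $\F_q$-algebra, the \emph{twist} $f^{(i)}$ is obtained by raising the coefficients to the power $q^i$. Put
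\[
\Phi(t,b)=I+\varpi\sum_{j=0}^n(\varpi t)^jB_j,\qquad
\Phi_\ell=\Phi\,\Phi^{(1)}\cdots\Phi^{(\ell-1)},\qquad
\Psi=\lim_{\ell\to\infty}\Phi_\ell .
\]
The limit is analytic for $|t|\le q$ and $\|b\|\le q^{1/2}$, and on this domain all these matrices take values in $\GL_r(\OO)$. We have
\[
\Psi=\Phi_\ell\Psi^{(\ell)},\qquad \Pi(b)=\Psi(T,b).
\]
The matrix $\Phi_\ell$ has degree at most $n\ell$ in $t$ and less than $q^\ell$ in $b$. The entries of $\Phi_\ell(T,b)$ lie in $\F_q[\varpi,b]$ and have degree $O(q^\ell)$.

For $x=(b,v)\in\OO^s\times\Mat_r(\OO)$, define
\[
G(x)=\Pi(b)^{-1}v,\qquad G_\ell(x)=\Phi_\ell(T,b)^{-1}v=\Psi^{(\ell)}(T,b)\,G(x).
\]
The graph of $\Pi$ is $\Gamma=\{G=I\}$. The map $G$ is $1$-Lipschitz, the map $G_\ell$ is rational, and
\begin{equation}\label{e:crude}
\|G_\ell(x)-G(x)\|\le|\varpi|^{q^\ell}.
\end{equation}
Moreover, $\Psi^{(\ell)}(T,b)$ is a power series with integral coefficients in the $q^\ell$-th powers of the coordinates. Hence
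\begin{equation}\label{e:two}
\max\bigl\{\|G_\ell(x)-G_\ell(x')\|,\|b-b'\|^{q^\ell}\bigr\}
=\max\bigl\{\|G(x)-G(x')\|,\|b-b'\|^{q^\ell}\bigr\}.
\end{equation}

\subsubsection{Definable functions}
Let $\C\langle\varpi t\rangle$ be the Tate algebra of the disc $|t|\le q$, with its Gauss norm. For $\rho\in q^{\mathbb N}$, let $\mathcal P(r,n,\rho)$ be the set of pairs $(\Theta,\Xi(T))$ such that:
\begin{itemize}
\item $\Theta\in\Mat_r(\C[t])$ has degree at most $n$, and $\det\Theta\in\C^\times(t-T^q)^w$ for some $w$;
\item $\Xi\in\GL_r(\C\langle\varpi t\rangle)$ satisfies $\Xi=\Theta\,\Xi^{(1)}$ and $\|\Xi^{\pm1}\|\le\rho$.
\end{itemize}
In the language of \cite{ABP,Pap}, $\Theta^{(-1)}$ is the matrix of a $t$-motive, $\Xi$ is a rigid analytic trivialisation, and $\Xi(T)^{-1}$ is the period matrix. The word \emph{restricted} refers to the bound $\rho$.

\begin{prop}\label{p:examples}
The following are existentially definable in $\Cper$.
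\begin{enumerate}
\item The sets $\mathcal P(r,n,\rho)$.
\item The restriction of $(\omega,z)\mapsto(g_1(\omega),\dots,g_r(\omega),\exp_\omega(z))$ to an affinoid of $\Omega^r\times\A^1$ given by algebraic inequalities. Here $T+\sum g_j(\omega)\tau^j$ is the Drinfeld module of the lattice with basis $\omega$, and $\exp_\omega$ is its exponential.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The coefficients of $\Theta=\Xi(\Xi^{(1)})^{-1}$ are bounded in terms of $\rho$. So $\Xi=\Theta\Xi^{(1)}$ is bounded on $|t|\le q^q$ in terms of $n$ and $\rho$. Hence a truncation $\Xi_0$ of $\Xi$, of bounded degree, satisfies $\|\Xi-\Xi_0\|\le|\varpi|/\rho$. Then $U=\Xi_0^{-1}\Xi\equiv I\pmod\varpi$.

The quotient of $\det\Xi$ by $\prod_{i\ge1}(1-\varpi^{q^i}t)^w$ is a unit proportional to its own twist, so it is constant. Thus $\det\Xi_0=\gamma\epsilon$, with $\gamma\in\C^\times$ and a polynomial $\epsilon\equiv1\pmod\varpi$. Put $M=\Xi_0^{-1}\Theta\Xi_0^{(1)}=U(U^{(1)})^{-1}$. The matrices $\epsilon M$ and $\epsilon I$ are polynomials of bounded degree congruent to $I$. After enlarging $n$, they equal $\Phi(t,b)$ and $\Phi(t,b')$ for some integral $b,b'$. Iterating $U=MU^{(1)}$ gives
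\[
\Xi(T)=\Xi_0(T)\,\Pi(b)\,\Pi(b')^{-1}.
\]
Conversely, suppose that $\Xi_0,\gamma,b,b'$ satisfy these algebraic identities and that $\|\Xi_0^{\pm1}\|\le\rho$. Then $\Xi_0\Psi(t,b)\Psi(t,b')^{-1}$ is a solution with the required bounds.

(2) Let $y=\exp_\omega(z)$, and let $f_z=\sum_{i\ge0}\exp_\omega(z/T^{i+1})t^i$ be the Anderson generating function. We recall from \cite[\S4.2]{Pel1} that
\begin{equation}\label{e:agf}
\sum_{j=1}^rg_jf_z^{(j)}=y+(t-T)f_z,\qquad \sum_{j=1}^rg_jf_z^{(j)}(T)=y-z,
\end{equation}
and that $(f_{\omega_i}^{(j)})_{1\le j,i\le r}$ is invertible on $|t|\le q$. Append to this matrix the column $(f_z^{(j)})_j$ and then the row $(0,\dots,0,1)$, and call the result $\Upsilon$. Twisting \eqref{e:agf} gives $\Upsilon^{(1)}=\Theta^{\mathsf T}\Upsilon$. Here $\Theta$ has degree one in $t$, its coefficients are rational in $(g,y)$, and its determinant is proportional to $t-T^q$. So (1) applies to the inverse transpose of $\Upsilon$.

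Any other invertible solution with the same last row at $t=T$ is $\Upsilon\gamma$, where $\gamma\in\GL_{r+1}(\F_q[t])$ has last row $(0,\dots,0,1)$. It corresponds to another basis $\omega$ and another logarithm $z$ of $y$. By \eqref{e:agf}, $\Upsilon(T)$ and $(g,y)$ determine $\omega$ and $z$ polynomially. Finally, $\Upsilon^{\pm1}$ is analytic in $(\omega,z)$, so it is bounded on an affinoid.
\end{proof}

\subsection{Algebraic and analytic estimates}

\subsubsection{Elimination theory}
We use B\'ezout's inequality \cite{Hei} and the following facts about $\A^\nu$ over an algebraically closed field.
\begin{enumerate}
\item[(E1)] An irreducible variety of degree $\Delta$ is defined by polynomials of degree at most $\Delta$, and these generate its ideal at its smooth points \cite{Hei,Mum}.
\item[(E2)] If $f$ vanishes on the common zeros of polynomials of degree at most $\Delta$, where $\Delta\ge3$, then $f^{\Delta^\nu}$ lies in the ideal that they generate \cite{Kol}.
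\item[(E3)] On an irreducible variety of dimension $e$ and degree $\Delta$, the polynomials of degree at most $M$ span a space of dimension at most $\Delta\binom{M+e}e$ \cite{Cha}.
\end{enumerate}
We apply these over $k$, treating $\varpi$ as a variable. It follows that a set of complexity at most $D$ has $\poly(D)$ irreducible components over $F'$. These components, and the closures of their projections, have complexity $\poly(D)$.

An \emph{$F'$-variety} is an $F'$-irreducible closed subset $W$ of an affine space. If $W$ has complexity at most $D$, the same bounds hold over $F'(W)$, whose elements we write as quotients of polynomials. By Cramer's rule, they also hold for solutions of linear systems over $F'(W)$ whose size and degrees are $\poly(D)$.

A point of $W(\C)$ is \emph{generic} if it lies on no smaller $F'$-variety. Since $F'$ is countable, generic points are dense by Baire's theorem. A \emph{fibre of complexity $D$} is a set $V_c$, where $V$ has complexity at most $D$ and $c$ is a tuple in $\C$ of bounded length.

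\begin{lem}\label{l:dist}
There is $L=\poly(D)$ with the following properties.
\begin{enumerate}
\item Let $W$ be an $F'$-variety of complexity at most $D$. Let $Y_x\subset\A^s$, for $x\in W$, be the fibres of a set of complexity at most $D$. There is $J\in k[\varpi,x]$ of degree at most $L$, not vanishing identically on $W$, such that
\[
|J(x_0)|\dist(b,Y_{x_0})^L\le\|x-x_0\|
\]
for all generic $x,x_0\in W(\OO)$ and all $b\in Y_x(\OO)$.
\item If $Y\subset\A^s$ is defined by polynomials $P_i\in k[\varpi,b]$ of degree at most $D$, then
\[
|\varpi|^L\dist(b,Y)^L\le\max_i|P_i(b)|\qquad(b\in\OO^s).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $K=F'(W)$. For each $K$-component of the generic fibre, choose a $k$-linear Noether projection $z$. Let $\xi$ be a vector of indeterminates. The minimal polynomial of $\xi\cdot b$ over $K(z,\xi)$ is monic, with coefficients in $K[z,\xi]$. After specialising $z$, its roots have the form $\xi\cdot b_i$, for points $b_i$ of the component.

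Evaluate these polynomials at $z(b)$ and $\xi\cdot b$, multiply them, and clear denominators by a polynomial $J(x)$. We obtain $\chi\in k[\varpi,x,b,\xi]$ of degree $\poly(D)$. For generic $x$, it vanishes identically in $\xi$ when $b\in Y_x$. By Gauss's lemma, its Gauss norm in $\xi$ is
\[
\|\chi(x,b)\|=|J(x)|\prod_i\|b-b_i\|\ge|J(x)|\dist(b,Y_x)^L .
\]
The coefficients of $\chi$ are $1$-Lipschitz on the unit polydisc, which gives (1).

For (2), take $W$ to be a point. Then $J$ is a nonzero element of $k[\varpi]$, so $|J|\ge|\varpi|^{\deg J}$. After multiplication by another such polynomial of degree $\poly(D)$, the coefficients of $\chi$ vanish on the zero set of the $P_i$ in $\A^{1+s}_k$. Now apply (E2), and note that elements of $k[\varpi,b]$ are bounded by $1$ on $\OO^s$.
\end{proof}

The next lemma removes jumps of dimension in a family.

\begin{lem}\label{l:flat}
Let $V\subset\A^N\times\A^m$ have complexity at most $D$, let $c\in\C^m$ and let $h\ge0$. The points where $V_c$ has local dimension at most $h$ are covered by $\poly(D)$ sets $W_{c'}\subset V_c$ of the following kind. The integer $m'$ is bounded, $c'\in\OO^{m'}$, the set $W\subset\A^N\times\A^{m'}$ has complexity $\poly(D)$, and every fibre of $W$ has dimension at most $h$.
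\end{lem}

\begin{proof}
After inverting some parameters, we may assume that $c\in\OO^m$. Let $U$ be an $F'$-variety containing $c$, at first $U=\A^m$. Let $V_i$ be the $F'$-components of $V\cap(\A^N\times U)$. We choose polynomials of degree $\poly(D)$ as follows.
\begin{itemize}
\item If $V_i$ does not dominate $U$, choose a polynomial in the parameters that vanishes on $V_i$ but not on $U$.
\item If $V_i$ dominates $U$ and $\dim V_i\le\dim U+h$, consider each set $\sigma$ of $h+1$ coordinates of $\A^N$. Choose a polynomial $P_\sigma$, in these coordinates and the parameters, that vanishes on $V_i$ but not on $\A^N\times U$.
\end{itemize}
If one of these polynomials specialises to zero at $c$, replace $U$ by a smaller variety containing $c$ and start again. This happens at most $m$ times. Afterwards, by the fibre dimension theorem, every point to be covered lies on a $V_i$ of the second kind.

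Fix such a $V_i$. The coefficients of $P_\sigma$ define a rational map from $U$ to a projective space, which is regular at $c$. The closure $U_\sigma$ of its image has dimension at most $m$. So there are $k$-linear forms $a_{\sigma,0},\dots,a_{\sigma,m}$ with no common zero on $U_\sigma$, and they define a finite map $U_\sigma\to\mathbb P^m$. Number them so that $|a_{\sigma,0}(c)|$ is largest.

Let $W$ be the closure of the graph over $V_i$ of the functions $a_{\sigma,j}/a_{\sigma,0}$. Let $c'$ consist of $c$ and the values of these functions at $c$. Then $W_{c'}=(V_i)_c$. Since $U_\sigma\to\mathbb P^m$ is finite, the coordinates $\sigma$ of the points in any one fibre of $W$ satisfy one of finitely many nonzero polynomials. So every fibre has dimension at most $h$.
\end{proof}

\subsubsection{Analytic sets}
We refer to \cite{BGR,Ber,Con,Duc} for the following facts about closed analytic subsets of a closed polydisc.
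\begin{enumerate}
\item[(A1)] The fibre dimension inequality and the identity principle hold, and subsets of smaller dimension are nowhere dense in an equidimensional set. If a point is isolated in its fibre under an analytic map, then the map is finite near that point. The maximum of finitely many functions $|f_i|$ attains its minimum. In particular, distances smaller than $1$ are attained.
\item[(A2)] Let $S_1,\dots,S_N\subset\OO^s$ be irreducible of dimension $e$. For $\lambda$ in a dense Zariski open set of $k$-linear maps $\A^s\to\A^e$, each map $S_i\to\OO^e$ is finite, surjective and generically \'etale.
\item[(A3)] In the situation of (A2), prescribe on each $S_i$ an analytic function $f_i$ and countably many proper analytic subsets. There is $a\in\OO^e$ such that each fibre $S_i\cap\lambda^{-1}(a)$ avoids these subsets and contains a point where $|f_i|$ attains its maximum on $S_i$.
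\item[(A4)] On an irreducible set, the values of $\max_i|f_i|$ are dense in an interval.
\end{enumerate}
Here (A2) follows from Noether normalisation of the reduction and from generic smoothness. For (A3), the coefficients of the characteristic polynomial of $f_i$ attain their Gauss norms on all residue classes in a dense Zariski open set, and Baire's theorem applies within one such class. Statement (A4) follows from the connectedness of the Berkovich space.

Applying (A3) to the intersections of the components gives the following.

\begin{lem}\label{l:slice}
For an analytic set $S\subset\OO^s$ and $e\ge0$, some affine subspace meets $S$ in at least as many isolated points as $S$ has components of dimension $e$. In particular, if $Y$ is algebraic, then $Y\cap\OO^s$ has at most $\deg Y$ components, where $\deg Y$ is the sum of the degrees of the components of $Y$. \qed
\end{lem}

\subsection{Horizontal pairs}
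Let $Y\subset\A^s$ be an irreducible variety over $\C$, and let $Z\subset Y\times\Mat_r$ be algebraic. We call $(Y,Z)$ a \emph{horizontal pair of rank at most $h$} if
\begin{equation}\label{e:horizontal}
Z\cap\bigl(\OO^s\times\GL_r(\C)\bigr)=\bigcup_{Y'}\{(b,\Pi(b)g):b\in Y',\ g\in\cH_{Y'}\}.
\end{equation}
Here $Y'$ runs over the irreducible components of $Y\cap\OO^s$, and each $\cH_{Y'}\subset\GL_r$ is a nonempty algebraic set of dimension at most $h$. This property is preserved by right translation of $Z$, and by adding coordinates that $\Pi$ ignores.

Fix $b_0\in\OO^s$. For $f\in\C[t,b,v]$, let $f^{[q]}$ be obtained by raising the coefficients in $\C$ to the power $q$. Put
\[
f^\sigma(t,b,v)=\det\Phi(t,b)^{\deg_vf}\,
f^{[q]}\bigl(t,\,b^{(1)},\,\Phi(t,b)^{-1}v\,\Phi(t,b_0)\bigr).
\]
A variety in $\A^1\times\A^s\times\Mat_r$ is \emph{stable} if its ideal is preserved by $f\mapsto f^\sigma$.

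\begin{lem}\label{l:stable}
Let $\cZ$ be irreducible and stable, with $\det v$ not identically zero on it. Suppose that $\cZ$ dominates $\A^1\times Y$ with relative dimension $h$. Let $\cZ_T$ be its fibre at $t=T$. Then $(Y,\cZ_T)$ is a horizontal pair of rank at most $h$.
\end{lem}

\begin{proof}
Let $Y'$ be a component of $Y\cap\OO^s$, with affinoid algebra $\mathcal A$. It is Zariski dense in $Y$. Put $\mathcal L=\Frac\mathcal A\langle\varpi t\rangle$. Consider the $\mathcal L$-span, in $\mathcal L[g]$, of the polynomials
\[
f\bigl(t,b,\Psi(t,b)\,g\,\Psi(t,b_0)^{-1}\bigr),\qquad f\in I(\cZ),\quad\deg_vf\le\deg\cZ .
\]
Since $\Psi=\Phi\Psi^{(1)}$, twisting the coefficients replaces $f$ by $f^\sigma$, up to a unit. So this finite dimensional space is preserved by twisting, and its reduced echelon basis is fixed by twisting.

An element of $\mathcal L\subset(\Frac\mathcal A)(\!(t)\!)$ fixed by twisting lies in $\F_q(\!(t)\!)$. By specialising $b$, it also lies in $\Frac\C\langle t\rangle$, whose fixed field is $\F_q(t)$ \cite[Lemma~3.3.2]{Pap}. Hence the basis defines a subset of $\GL_r$ over $\F_q(t)$. Let $\cH\subset\A^1\times\GL_r$ be its Zariski closure. For $(t,b)$ outside a proper analytic subset of $\{|t|\le q\}\times Y'$, we have
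\begin{equation}\label{e:fibre}
\cZ_{t,b}\cap\GL_r=\Psi(t,b)\,\cH_t\,\Psi(t,b_0)^{-1}.
\end{equation}
In particular, the generic fibre of $\cH$ is nonempty, of pure dimension $h$. Since $T$ is transcendental over $\F_q$, so is $\cH_T$.

Now let $Y'$ vary. The two sides of \eqref{e:fibre} describe closed analytic subsets of $\{|t|\le q\}\times\OO^s\times\GL_r$, both of pure dimension $\dim\cZ$. They agree outside subsets of smaller dimension, so they are equal. Setting $t=T$ gives \eqref{e:horizontal}, with $\cH_{Y'}=\cH_T\Pi(b_0)^{-1}$.
\end{proof}

\section{The B\'ezout theorem and point counting}

\subsection{Multiplicity estimates}

\subsubsection{Formal germs}
Let $u=(u_1,\dots,u_e)$, with $1\le e\le s$. Let $b(u)\in\C[u]^s$ satisfy $b_0=b(0)\in\OO^s$. The $u$-adic limit
\[
\psi(t,u)=\lim_{\ell\to\infty}\Phi_\ell(t,b(u))\,\Phi_\ell(t,b_0)^{-1}
\]
exists in $\Mat_r(\C(t)[\![u]\!])$, and its coefficients are regular for $|t|\le q$. It satisfies
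\begin{equation}\label{e:psi}
\psi\equiv\Phi_\ell(t,b(u))\,\Phi_\ell(t,b_0)^{-1}\mod\bigl((b(u)-b_0)^{(\ell)}\bigr).
\end{equation}
For $f\in\C[t,b,v]$, let $\ord f$ be the order in $u$ of $f(t,b(u),\psi(t,u))$. Since $\psi^{(1)}=\Phi(t,b(u))^{-1}\psi\,\Phi(t,b_0)$, we have
\begin{equation}\label{e:ord}
\ord f^\sigma=q\ord f .
\end{equation}

\begin{prop}\label{p:germ}
There is a computable $\kappa_0$ with the following property. Let $D\ge2$, and assume:
\begin{enumerate}
\item $b(u)$ has coefficients in a field $K\supset F'$ in which $T$ is not a $p^j$-th power for any $p^j>D$;
\item there are linear forms $\lambda_1,\dots,\lambda_e$ and a power $Q\le D$ of $p$ such that each $\lambda_i(b(u)-b_0)-u_i^Q$ has order at least $D^{\kappa_0}$;
\item $W_0\subset\A^s\times\Mat_r$ is defined by polynomials over $\C$, of degree at most $D$, which vanish to order at least $D^{\kappa_0}$ at $(b(u),\psi(T,u))$.
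\end{enumerate}
Then there are $\delta,N\le D^{\kappa_0}$ such that the polynomials $f$ with $\deg f\le\delta$ and $\ord f\ge N$ define an irreducible stable variety $\cZ\supset\A^1\times\{(b_0,I)\}$. Those among them which involve only $b$ define a variety $Y$, and $\cZ$ dominates $\A^1\times Y$. If $h$ is the relative dimension, then
\[
\dim_{(b_0,I)}(W_0\cap\cZ_T)\ge h+e .
\]
\end{prop}

\begin{proof}
Let $\nu=1+s+r^2$ and $\beta=5\nu+1$. Fix an integer $\alpha$ that is large in terms of $\nu$ and $\beta$. We may enlarge $D$ beyond any constant that appears below, at the cost of enlarging $\kappa_0$.

\step{A gap in the orders of vanishing}
For an irreducible variety, let its order be the least order of an element of its ideal. Put
\[
\delta_i=D^{\alpha^i},\qquad N_i=\delta_{\nu+1}^{(\nu+2)(\nu-i)}.
\]
We construct irreducible varieties $\A^\nu=\cZ_0\supsetneq\cZ_1\supsetneq\cdots$ with $\deg\cZ_i\le\delta_i$ and $\ord\cZ_i\ge\delta_{i+1}N_i$. They all contain the line $\A^1\times\{(b_0,I)\}$.

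Suppose that some $f$ with $\deg f\le\delta_i^{\alpha-1}$ and $\ord f\ge N_i$ does not vanish on $\cZ_i$. The set $\cZ_i\cap\{f=0\}$ has degree at most $\delta_{i+1}$. In the ideal of each of its components, choose an element of least order. Applying (E1) and (E2) to the product of these elements, we find a component $\cZ_{i+1}$ with
\[
\ord\cZ_{i+1}\ge N_i/\delta_{i+1}^{\nu+1}\ge\delta_{i+2}N_{i+1}.
\]
The construction stops at some $i<\nu$. Put $\cZ=\cZ_i$, $\Delta=\delta_i$, $\delta=\Delta^{\alpha-1}$ and $N=N_i$. Then
\begin{equation}\label{e:gap}
\ord\cZ\ge\delta N,\qquad\text{and}\qquad
f\in I(\cZ)\ \text{ whenever }\deg f\le\delta\text{ and }\ord f\ge N .
\end{equation}
We choose $\kappa_0$ so that the orders in (2) and (3) are at least $\delta N$. Let $\ell=\lceil\log_qN\rceil$. Since $\ell=O(\log D)$, we may assume that $\ell\le\Delta$.

\step{Stability}
If $f\in I(\cZ)$ has degree at most $\Delta$, then $\deg f^\sigma=O(\Delta)$. So $f^\sigma\in I(\cZ)$ by \eqref{e:ord} and \eqref{e:gap}. Such $f$ define $\cZ$. Therefore the substitution in the definition of $f^\sigma$ maps a dense open subset of $\cZ$ into the conjugate variety $\cZ^{[q]}$, and $\cZ$ is stable.

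The closure of the projection of $\cZ$ to $\A^1\times\A^s$ is defined by polynomials $f(t,b)$ of degree at most $\Delta$. Their coefficients with respect to $t$ have order at least $N$, so they too lie in $I(\cZ)$. This closure is thus $\A^1\times Y$. Write $y=\dim Y$, so that $\dim\cZ=1+y+h$.

\step{The rank at generic $t$}
Put $M=\Delta^\beta$. Consider the linear map
\[
f(b,v)\longmapsto f\bigl(b(u),\Phi_\ell(t,b(u))\bigr)\bmod(u)^N
\]
on polynomials of degree at most $M$. Its matrix $\mathcal M(t)$ has entries in $K[t]$, of degree at most $n\ell M$. Let $\rho$ be its rank over $K(t)$. By \eqref{e:psi}, this rank does not change if we replace $\Phi_\ell(t,b(u))$ by $\psi$, since that is a linear change of the variables $v$.

Choose $y+h$ of the coordinates $(b,v)$ which, together with $t$, are algebraically independent on $\cZ$. Suppose that the monomials of degree at most $M$ in these coordinates had dependent images. Cramer's rule would give a relation of order at least $N$ and of total degree $O(\ell M^{\nu+1})$, which is at most $\delta$. This contradicts \eqref{e:gap}. Therefore
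\[
\rho\ge M^{y+h}/\nu!\,.
\]

\step{An inseparable specialisation}
Let $R=q^j$ be the least power of $q$ with $R\ge2(n+1)\ell MD$. Then $M\le R\le M\Delta^3$. By (1), the element $t_0=T^{1/R}$ has degree at least $R/D$ over $K$. Let $\rho'$ be the rank of $\mathcal M(t_0)$. By the Smith normal form, every minor of size $\rho$ is divisible by the $(\rho-\rho')$-th power of the minimal polynomial of $t_0$. Hence
\[
(\rho-\rho')R/D\le\rho\,n\ell M,
\]
and so $\rho'\ge\rho/2$. Choose monomials $f_1,\dots,f_{\rho'}$ whose images $\phi_i\in\C[u]$ at $t=t_0$ are linearly independent modulo $(u)^N$.

\step{Return to $t=T$}
Let $\mathfrak a\subset\C[\![u]\!]$ be the ideal generated by the $R$-th powers of the elements of $(u)^N$. It contains $(u)^{R(N+e)}$. The ring $\C[\![u]\!]$ is free over its subring of $R$-th powers. Hence the series
\begin{equation}\label{e:indep}
u^{Q\gamma}\phi_i^R,\qquad 0\le\gamma_1,\dots,\gamma_e<R/Q,\quad 1\le i\le\rho',
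\end{equation}
are linearly independent modulo $\mathfrak a$.

Raising the entries of $\Phi_\ell(t_0,b)$ to the power $R$ gives $\Phi_\ell^{(j)}(T,b)=\Phi_j(T,b)^{-1}\Phi_{\ell+j}(T,b)$. Consider therefore the polynomials
\begin{equation}\label{e:polys}
\lambda(b-b_0)^\gamma\,\det\Phi_j(T,b)^M\,
f_i\bigl(b^{(j)},\,\Phi_j(T,b)^{-1}v\,\Phi_{\ell+j}(T,b_0)\bigr).
\end{equation}
They have degree $O(RM)$ in $b$ and at most $M$ in $v$. By (2) and \eqref{e:psi}, their values at $(b(u),\psi(T,u))$ agree modulo $\mathfrak a$ with the series \eqref{e:indep}, up to a common unit.

Let $V$ be the union of the components of $W_0\cap\cZ_T$ through $(b_0,I)$. It has degree at most $\Delta^\nu$. Multiply an element of $I(V)$ by a polynomial that vanishes on the other components but not at $(b_0,I)$, and apply (E2). By (3) and \eqref{e:gap}, we see that $I(V)$ vanishes at $(b(u),\psi(T,u))$ to order at least
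\[
\delta N/\Delta^\nu\ge R(N+e).
\]
So the polynomials \eqref{e:polys} are linearly independent on $V$.

\step{The Hilbert function}
Embed $V$ by the entries of $v$ and the monomials in $b$ of degree at most $CR$. Here the constant $C$ is chosen so that the polynomials \eqref{e:polys} have degree at most $2M$ in the new coordinates. The projection of $V$ to $\A^s$ has dimension at most $y$. So the multidegrees of $V$ that involve more than $y$ hyperplanes in $b$ vanish, and the image has degree $O(R^y\Delta^\nu)$. By (E3),
\[
(R/Q)^eM^{y+h}\ll R^y\Delta^\nu M^{\dim V}.
\]
Since $M\le R\le M\Delta^3$ and $Q\le\Delta$, this gives $M^{e+h-\dim V}\ll\Delta^{5\nu}$. As $M=\Delta^{5\nu+1}$ and $\Delta$ is large, we conclude that $\dim V\ge h+e$.
\end{proof}

\subsubsection{The leaves of a variety}
From now on, $x=(b,v,c)$ denotes a point of $\A^s\times\Mat_r\times\A^m$. We write $b(x)$ and $c(x)$ for its components when needed. For $W$ in this space and $x\in W(\OO)$, the \emph{leaf} through $x$ is
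\[
\Lambda_x=\{x'\in W(\OO):c(x')=c(x),\ G(x')=G(x)\}.
\]
It is isomorphic to its projection to $\OO^s$.

\begin{prop}\label{p:leaves}
Let $W$ be an $F'$-variety of complexity at most $D$. Assume that $W(\OO)\ne\emptyset$, that $\det v$ is not identically zero on $W$, and that all fibres $W_c$ have dimension at most $h$, where $h\ge1$. Fix a basis of the $k$-linear forms in $b$. Then there are a subset $\lambda=(\lambda_1,\dots,\lambda_e)$ of this basis, an integer $L_0=\poly(D)$, a polynomial $J\in k[\varpi,x]$ of degree $\poly(D)$ not vanishing identically on $W$, and families $(Y_x,Z_x)$ of complexity $\poly(D)$, with the following properties.
\begin{enumerate}
\item[(a)] If $x,x'\in W(\OO)$ and $\|x-x'\|<|J(x)|$, then
\[
|J(x)|\,\|x-x'\|^{L_0}\le\max\bigl\{\|G(x)-G(x')\|,\ \|c-c'\|,\ \|\lambda(b-b')\|\bigr\}.
\]
\item[(b)] For generic $x\in W(\OO)$, the pair $(Y_x,Z_x)$ is horizontal of rank at most $h-1$. The germ of $\Lambda_x$ at $x$ has dimension $e$ and projects into $Y_x$.
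\item[(c)] For generic $x,x_0\in W(\OO)$ and $b\in Y_x(\OO)$, we have $|J(x_0)|\dist(b,Y_{x_0})^{L_0}\le\|x-x_0\|$.
\end{enumerate}
The bounds do not depend on the chosen basis.
\end{prop}

\begin{proof}
Let $K=F'(W)$. Let $D_1=\poly(D)$ bound both $D$ and the degree of $W$, viewed as a $k$-variety with $\varpi$ as a coordinate. The field $K$ has degree at most $D_1$ over a purely transcendental extension of $F'$. So $T$ is not a $p^j$-th power in $K$ for $p^j>D_1$. For a power $Q$ of $p$, let $P(Q)$ be the least power of $p$ that is at least $(D_1Q)^{\kappa_0}$.

\step{Choice of $\lambda$}
Let $\ell$ be least such that $q^\ell$ exceeds the result of applying $Q\mapsto QP(Q)$ to $1$ a total of $s$ times. Then $q^\ell=\poly(D)$. Consider the subfield
\[
E=F'\bigl(c,\ G_\ell(x),\ x^{(\ell)}\bigr)\subset K .
\]
The extension $K/E$ is purely inseparable. Since $v=\Phi_\ell(T,b)G_\ell(x)$, it is generated by $b$.

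Start with $Q=1$ and with $\lambda$ equal to the whole basis. Whenever some $\lambda_i^{P(Q)}$ lies in the field generated over $E$ by the other $\lambda_j$, remove $\lambda_i$ and replace $Q$ by $QP(Q)$. When this stops, put $P=P(Q)$. Then
\begin{equation}\label{e:tower}
Q<q^\ell,\qquad K^Q\subset E(\lambda),\qquad\lambda_i^P\notin E(\lambda_j:j\ne i)\ \text{ for all }i.
\end{equation}

\step{Proof of {\rm(a)}}
The local ring $K\otimes_{E(\lambda)}K$ is the quotient of $K[x']$ by the equations of $W$ in $x'$ and the entries of
\[
(x'-x)^{(\ell)},\qquad c'-c,\qquad\lambda(b'-b),\qquad G_\ell(x')-G_\ell(x).
\]
In the last expression we clear the denominators $\det\Phi_\ell$, which have absolute value $1$ on $\OO^s$. By \eqref{e:tower}, each $(x'_j-x_j)^Q$ vanishes in this ring. By (E1), this is the solvability of a linear system over $K$ of size and degree $\poly(D)$.

Solve the system and clear denominators by a polynomial $J(x)$. The coefficients then lie in $k[\varpi,x,x']$, so they are bounded by $1$ at integral points. With \eqref{e:two}, we obtain
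\[
|J(x)|\,\|x-x'\|^Q\le\max\bigl\{\|G(x)-G(x')\|,\|c-c'\|,\|\lambda(b-b')\|,\|x-x'\|^{q^\ell}\bigr\}.
\]
If $0<\|x-x'\|<|J(x)|$, the last term is smaller than the left side. This proves (a).

\step{Construction of a germ}
If $e=0$, take $Y_x=\{b\}$ and $Z_x=\{(b,v)\}$. Then (b) follows from (a). Assume now that $e\ge1$.

By \eqref{e:tower}, for $p^j<P$ the elements $\lambda_i^{p^j}$ generate $E(\lambda^{p^j})$ minimally over $E$. Minimal generators of a purely inseparable extension are $p$-independent over the base. So $[E(\lambda):E(\lambda^P)]=P^e$. Hence $\lambda_i\mapsto\lambda_i+u_i$ defines an $E$-algebra homomorphism
\[
\theta\colon E(\lambda)\to K[u]/(u_1^P,\dots,u_e^P).
\]
For $a\in K$, let $a(u)$ be obtained by taking $Q$-th roots of the coefficients of $\theta(a^Q)$. The map $a\mapsto a(u)$ is an $E$-algebra homomorphism from $K$ to $K^{1/Q}[u]/(u_1^P,\dots,u_e^P)$. It satisfies $a(0)=a$ and $\lambda_i(u)=\lambda_i+u_i^Q$.

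Consequently $x(u)$ satisfies the equations of $W$, and $c$, $G_\ell$ and $b^{(\ell)}$ are constant along it. Lift $b(u)$ to a vector of polynomials. By \eqref{e:psi}, we have $v(u)\equiv\psi(T,u)v$ modulo $(u)^P$.

Embed $K$ in $\C$ through a generic point $x\in W(\OO)$. Proposition~\ref{p:germ} now applies, with $D_1Q$ for $D$, with $K^{1/Q}$ for $K$, and with $W_0=W_c\,v^{-1}$. Let $\cZ$ and $Y$ be the resulting varieties, and let $h'$ be the relative dimension. Put $Y_x=Y$ and $Z_x=\cZ_Tv$.

\step{Complexity}
The coefficients of $\theta(b_j^Q)$ are the coordinates of $(b'_j)^Q$ in the basis of $K\otimes_{E(\lambda^P)}K$ formed by monomials in $\lambda(b'-b)$. As in the proof of (a), they solve a linear system over $K$ of size and degree $\poly(D)$. The equations of $\cZ$ and $Y$ are in turn the solutions of the linear conditions $\deg f\le\delta$ and $\ord f\ge N$. After raising them to the power $Q$, we see that $Y_x$ and $Z_x$ form families of complexity $\poly(D)$.

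Any two generic points are conjugate under an automorphism of $\C$ over $F'$. Such an automorphism preserves irreducibility, stability and dimensions. So the conclusions of Proposition~\ref{p:germ} hold for the fibres of these families at every generic point of $W(\OO)$.

\step{Proof of {\rm(b)} and {\rm(c)}}
By Lemma~\ref{l:stable}, the pair $(Y_x,Z_x)$ is horizontal of rank at most $h'$. Moreover,
\[
h'+e\le\dim_{(b,v)}(W_c\cap Z_x)\le h,
\]
so $h'\le h-1$. Near $(b,v)$, the map $G$ sends $W_c\cap Z_x$ into an algebraic set of dimension at most $h'$. Hence $\Lambda_x\cap Z_x$ has dimension at least $e$ at $x$.

By (a), the map $\lambda$ is injective on $\Lambda_x$ near $x$. It therefore sends the germ of $\Lambda_x\cap Z_x$ finitely onto a neighbourhood of $\lambda(b)$ in $\A^e$. By injectivity again, this germ is the whole germ of $\Lambda_x$. This proves (b).

Finally, multiply $J$ by the polynomial of Lemma~\ref{l:dist}(1) and enlarge $L_0$. This preserves (a) and gives (c).
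\end{proof}

\subsection{The B\'ezout theorem}

\subsubsection{The inductive statement}
We prove the following assertion by induction on $h$, for all numbers of variables at once.
\begin{itemize}
\item[$(\mathrm B_h)$] If $V_c\subset\A^s\times\Mat_r$ is a fibre of complexity $D$, then $V_c\cap\Gamma$ has at most $\poly(D)$ isolated points at which $V_c$ has dimension at most $h$.
\end{itemize}
The case $h=0$ is B\'ezout's inequality.

\begin{lem}\label{l:components}
Assume $(\mathrm B_h)$. Let $(Y,Z)$ be a horizontal pair of rank at most $h$, and let $V_c\subset Y\times\Mat_r$. Suppose that $Y$, $Z$ and $V_c$ are fibres of complexity $D$. Then $V_c\cap\Gamma$ has $\poly(D)$ irreducible components.
\end{lem}

\begin{proof}
An affine subspace costs a bounded number of parameters. By Lemma~\ref{l:slice}, it therefore suffices to count isolated points, and there are $\poly(D)$ components $Y'$ of $Y\cap\OO^s$. For each $Y'$, choose $g\in\cH_{Y'}$. The translate $Zg^{-1}$ contains the graph of $\Pi$ over $Y'$.

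An isolated point of $V_c\cap\Gamma$ over $Y'$ thus lies on $V_c\cap Zg^{-1}$, and it is isolated in its fibre under $G$. Near this point, $G$ maps $V_c\cap Zg^{-1}$ into a set of dimension at most $h$. So $V_c\cap Zg^{-1}$ has dimension at most $h$ there. Now apply $(\mathrm B_h)$, with the entries of $g$ as further parameters.
\end{proof}

For the rest of this subsection, fix $h\ge1$ and assume $(\mathrm B_{h-1})$. The next proposition locates the points where $\Gamma$ comes close to a variety of dimension $h$. It is essential that the numbers $\eta_i$ may be of unrelated sizes.

\begin{prop}\label{p:near}
Let $W\subset\A^s\times\Mat_r\times\A^m$ have complexity at most $D$, with all fibres of dimension at most $h$. There is $L=\poly(D)$ with the following property. Let $c\in\OO^m$, and let finitely many points $b_i\in\OO^s$ and real numbers $\eta_i$ satisfy
\[
\dist\bigl((b_i,\Pi(b_i),c),W\bigr)\le\eta_i,\qquad 0<\eta_i\le|\varpi|^L .
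\]
Then there are at most $L$ horizontal pairs $(Y,Z)$ of rank at most $h-1$, which are fibres of complexity $L$, such that every $b_i$ satisfies $\dist(b_i,Y)^L\le\eta_i$ for one of them.
\end{prop}

We shall prove this by induction on $\dim W$, together with the next lemma.

\subsubsection{Clusters of approximate solutions}
Let $W,\lambda,J,L_0$ be as in Proposition~\ref{p:leaves}, and put $\Sigma=W\cap\{J=0\}$. Fix $c\in\OO^m$ and $a\in\OO^e$. Put
\[
\varepsilon(x)=\max\bigl\{\|G(x)-I\|,\ \|c(x)-c\|\bigr\},\qquad
\rho(x)=(\varpi J(x))^{L_0+1}.
\]
An \emph{approximate solution} is a point $x\in W(\OO)$ with $\lambda(b(x))=a$ and $\varepsilon(x)\le|\rho(x)|$.

\begin{lem}\label{l:clusters}
Assume that Proposition~\ref{p:near} holds for $\Sigma$. Then every finite set of approximate solutions with $J\ne0$ can be divided into $\poly(D)$ classes, such that $\|x-x'\|<|J(x)|$ whenever $x$ and $x'$ lie in the same class.
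\end{lem}

\begin{proof}
Let $x,x'$ be approximate solutions with $\|x-x'\|<|J(x)|$. Then $|J(x')|=|J(x)|$, and Proposition~\ref{p:leaves}(a) gives $\|x-x'\|\le|\varpi J(x)|$. So no approximate solution has distance from $x$ strictly between $|\varpi J(x)|$ and $|J(x)|$.

Suppose that an irreducible analytic set maps analytically into the approximate solutions, and that its image contains a point $x$ with $J(x)\ne0$. By (A4), the whole image lies at distance less than $|J(x)|$ from $x$. It thus suffices to cover the given points by $\poly(D)$ such images.

Let $L'$ be the exponent of Lemma~\ref{l:dist}(2) for $\Sigma$, and let $L''$ be that of Proposition~\ref{p:near} for $\Sigma$. Put $L_1=2L'L''$. Let $\ell$ be least with $q^\ell\ge2L_1(L_0+1)$.

\step{Points far from $\Sigma$}
Consider the points with $|J(x)|\ge|\varpi|^{L_1}$. They satisfy $|\varpi|^{q^\ell}\le|\rho(x)|$. By \eqref{e:crude}, the approximate solutions of this kind are exactly the projections of the integral solutions of
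\[
\begin{gathered}
x\in W,\qquad\lambda(b)=a,\qquad J(x)z_0=\varpi^{L_1},\\
G_\ell(x)-I=\rho(x)z_1,\qquad c(x)-c=\rho(x)z_2 .
\end{gathered}
\]
Here the $z_i$ are new variables of the appropriate sizes. This system is algebraic, of degree $\poly(D)$. By Lemma~\ref{l:slice}, its integral solutions form $\poly(D)$ irreducible analytic sets.

\step{Points close to $\Sigma$}
Now let $0<|J(x)|<|\varpi|^{L_1}$, and put $\eta=|J(x)|^{1/(2L')}$. Then $\eta\le|\varpi|^{L''}$, and Lemma~\ref{l:dist}(2) gives $\dist(x,\Sigma)\le\eta$. The point $(b,\Pi(b),c)$ lies at distance $\varepsilon(x)\le\eta$ from $x$.

Apply Proposition~\ref{p:near} for $\Sigma$ to all these points together. We obtain $\poly(D)$ horizontal pairs $(Y,Z)$ of rank at most $h-1$. For each $x$, one of the varieties $Y$ contains an integral point $b'$ with $\|b-b'\|^{L_1}\le|J(x)|$. By the choice of $\ell$,
\begin{equation}\label{e:close}
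\|b-b'\|^{q^\ell}\le|J(x)|^{2(L_0+1)}\le|\rho(x)|.
\end{equation}
For each $Y$, consider the integral solutions of
\[
\begin{gathered}
b'\in Y,\qquad x\in W,\qquad\lambda(b)=a,\qquad(b-b')^{(\ell)}=\rho(x)z_0,\\
G_\ell(x)-G_\ell(b',\Pi(b'))=\rho(x)z_1,\qquad c(x)-c=\rho(x)z_2 .
\end{gathered}
\]
By \eqref{e:two}, the component $x$ of any solution is an approximate solution. By \eqref{e:two} and \eqref{e:close}, each of our points arises in this way. In this system $\Pi$ is evaluated only at $b'\in Y$, and all other variables are coordinates that $\Pi$ ignores. By $(\mathrm B_{h-1})$ and Lemma~\ref{l:components}, its solution set has $\poly(D)$ components.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:near}]
We may assume that $W$ is an $F'$-variety, and that the proposition holds in smaller dimension. Write $\hat x_i=(b_i,\Pi(b_i),c)$. If $W(\OO)$ is empty, or if $\det v$ vanishes on $W$, then $\dist(\hat x_i,W)=1$ and there is nothing to prove.

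Choose generic points $x_i\in W(\OO)$ with $\|x_i-\hat x_i\|\le\eta_i$. Then $\varepsilon(x_i)\le\eta_i$. Let $S_i$ be a component of $\Lambda_{x_i}$ through $x_i$ of the largest dimension. By (A2), we can choose a basis of linear forms such that, for each $i$, any $\dim S_i$ of them give a finite surjective map on $S_i$. Apply Proposition~\ref{p:leaves} to this basis. By its part (b), every $S_i$ has dimension $e$. Put $L_2=2(L_0+1)$.

\step{Points close to $\Sigma$}
Suppose that $|\varpi J(x_i)|^{L_2}<\eta_i$. If $L\ge2L_2$, then $|J(x_i)|\le\eta_i^{1/(2L_2)}$. Let $L'$ be the exponent of Lemma~\ref{l:dist}(2) for $\Sigma$. If $L\ge4L'L_2$, that lemma gives
\[
\dist(\hat x_i,\Sigma)\le\eta_i^{1/(4L'L_2)}.
\]
For $L=\poly(D)$ large enough, these indices are handled by the proposition for $\Sigma$. So we may assume that
\begin{equation}\label{e:eta}
\eta_i\le|\varpi J(x_i)|^{L_2}\quad\text{for all }i.
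\end{equation}

\step{Moving along the leaves}
No nonzero element of $F'[W]$ vanishes identically on $S_i$, because $x_i$ is generic. By (A3), there are $a\in\OO^e$ and generic points $x_i'\in S_i$ with
\[
\lambda(b(x'_i))=a,\qquad|J(x'_i)|\ge|J(x_i)|.
\]
The function $\varepsilon$ is constant on leaves, so $\varepsilon(x_i')\le\eta_i$. By \eqref{e:eta}, the $x'_i$ are approximate solutions. By Proposition~\ref{p:leaves}(b), the germ of $S_i$ at $x'_i$ projects into $Y_{x'_i}$. Since $S_i$ is irreducible, all of it does. In particular,
\begin{equation}\label{e:inY}
b(x_i)\in Y_{x'_i}.
\end{equation}

\step{One pair for each class}
Divide the $x_i'$ into $\poly(D)$ classes by Lemma~\ref{l:clusters}. In each class, choose an index $j$ for which $\eta_j$ is smallest. Let $i$ lie in the same class. Then
\[
|J(x'_j)|=|J(x'_i)|\ge\eta_i^{1/L_2}.
\]
Parts (a) and (c) of Proposition~\ref{p:leaves}, with \eqref{e:inY}, give
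\[
|J(x_i')|\,\|x'_i-x'_j\|^{L_0}\le\eta_i,\qquad
|J(x'_j)|\dist\bigl(b(x_i),Y_{x'_j}\bigr)^{L_0}\le\|x'_i-x'_j\|.
\]
Therefore
\[
\dist\bigl(b(x_i),Y_{x'_j}\bigr)^{L_0^2}\le\eta_i^{1-(L_0+1)/L_2}=\eta_i^{1/2}.
\]
Since $\|b_i-b(x_i)\|\le\eta_i$, the pairs $(Y_{x'_j},Z_{x'_j})$ have the required properties.
\end{proof}

\subsubsection{End of the induction}

\begin{proof}[Proof of $(\mathrm B_h)$ and of Theorem~\ref{B}]
By Lemma~\ref{l:flat}, it suffices to count the isolated points of $W_c\cap\Gamma$ when $c\in\OO^m$ and all fibres of $W$ have dimension at most $h$. We argue by induction on $\dim W$. As before, we may assume that Proposition~\ref{p:leaves} applies to $W$.

Suppose that $e\ge1$. Generic points are dense, and none of them is isolated in its leaf. By (A1), being isolated in one's leaf is an open condition. So there are no isolated points.

Suppose that $e=0$. The isolated points with $J=0$ are isolated in $\Sigma_c\cap\Gamma$, and the induction counts them. The others are approximate solutions with $\varepsilon=0$. By Proposition~\ref{p:leaves}(a), each class of Lemma~\ref{l:clusters} contains at most one of them. This proves $(\mathrm B_h)$.

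Theorem~\ref{B} is now Lemma~\ref{l:components} for the pair $(\A^s,\A^s\times\Mat_r)$, which is horizontal of rank at most $r^2$.
\end{proof}

\subsection{Wilkie's conjecture}

\subsubsection{An auxiliary polynomial}
For $S$ as in \eqref{e:S}, let $S^+$ be defined by the same equations on the polydisc $\|b\|\le q^{1/2}$. On this polydisc,
\[
\Pi(b)=\Phi(T,b)\,\Pi(\tilde b),\qquad\text{where}\quad
\tilde B_j=\varpi^{(q-1)(j+1)}B_j^{(1)}\in\Mat_r(\OO).
\]
So $b\mapsto(\tilde b,\varpi^{1/2}b)$ identifies $S^+$ with a set of the form \eqref{e:S}, of complexity $O(D)$, with $\varpi^{-1/2}$ as a further parameter. Thus Theorem~\ref{B} also holds for $S^+$ and for its intersections with affine subspaces.

Put $\mathsf h=\lceil\log_qH\rceil$. The set $\C^l(d,H)$ is finite by Northcott's theorem.

\begin{lem}\label{l:aux}
Let $e\ge0$, and let $\pi'\colon\A^s\to\A^{e+1}$ be a coordinate projection. There is a nonzero $P\in A[X_1,\dots,X_{e+1}]$, of degree $\poly(Dd\mathsf h)$ in $T$ and $X$, with the following property. If $b\in S$, $\dim_bS=e$ and $\pi'(b)\in\C^{e+1}(d,H)$, then $P(\pi'(b))=0$.
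\end{lem}

\begin{proof}
Let $S'$ be the union of the components of $S^+$ of dimension $e$. Use the coordinates $w=\varpi^{1/2}b$, so that $S'$ lies in the unit polydisc. By (A2), after a $k$-linear change we can write $w=(w',w'')$, where $w'\colon S'\to\OO^e$ is finite and generically \'etale. Its degree $\mu$ is the number of points in a general fibre. These points are isolated in an affine section of $S^+$, so $\mu=\poly(D)$.

Each coordinate of $w''$ satisfies a monic equation of degree $\mu$ over $\OO\langle w'\rangle$. Hence any polynomial in $w$ restricts to $S'$ as a series
\begin{equation}\label{e:series}
\sum_{\alpha,\beta}p_{\alpha\beta}\,w'^\alpha w''^\beta,\qquad0\le\beta_j<\mu,
\end{equation}
whose coefficients are bounded by the Gauss norm of the polynomial.

Let $\delta\ge1$ be an integer, and put $E=(e+1)\delta\mathsf h$. We look for $P$ of degree at most $\delta$ in each $X_j$ and less than $E$ in $T$. Such polynomials form an $\F_q$-space of dimension greater than $E\delta^{e+1}$. For each of the finitely many points $a_i=\pi'(b_i)$ in the statement, fix one preimage $b_i$.

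The expansion \eqref{e:series} of $P\circ\pi'$ has $|p_{\alpha\beta}|\le q^{3E/2}$. Since $\|w(b_i)\|\le q^{-1/2}$, the terms with $|\alpha|\ge9dE$ contribute at most $q^{-3dE}$ at each $b_i$. There are at most $N=\mu^s(9dE)^e$ other terms. The vectors of their values at the points $b_i$ generate a submodule of $\OO^N$. Since $\OO$ is a valuation ring, at most $N$ of these vectors already generate it. So if
\begin{equation}\label{e:small}
|P(a_i)|\le q^{-3dE}
\end{equation}
holds at the corresponding points, it holds at all the $a_i$.

We always have $|P(a_i)|\le q^E$, and $[F_\infty(a_i):F_\infty]\le d$. So \eqref{e:small} imposes at most $4d^2E$ linear conditions over $\F_q$ at each point. A nonzero solution $P$ therefore exists as soon as
\[
\delta^{e+1}\ge4d^2\mu^s\bigl(9d(e+1)\delta\mathsf h\bigr)^e,
\]
and this holds for some $\delta=\poly(Dd\mathsf h)$. The number $P(a_i)$ has degree at most $d$ and logarithmic height at most $2E$. If it were nonzero, the product formula would give $|P(a_i)|\ge q^{-2dE}$, contrary to \eqref{e:small}.
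\end{proof}

\subsubsection{Counting in blocks}

\begin{proof}[Proof of Theorem~\ref{C}]
Let $Y\subset\A^l$ be an $F'$-variety of dimension $y\ge1$ and complexity $\poly(Dd\mathsf h)$. Put $S_Y=S\cap\pi^{-1}(Y)$. For $b\in S_Y$, let $e(b)$ be the dimension at $b$ of the fibre of $\pi|_S$ through $b$. Call $b$ \emph{deficient for $Y$} if
\[
\dim_bS_Y<y+e(b).
\]

\step{Points that are not deficient}
Cut $S_Y$ by $e(b)$ hyperplanes through $b$, chosen so that $b$ becomes isolated in its fibre. If $b$ is not deficient, the resulting germ has dimension at least $y$ and is finite over $Y$. So the image of every neighbourhood of $b$ contains a branch of $Y$.

\step{Deficient points}
We claim that the points of $Y(d,H)$ with a deficient preimage lie on a hypersurface of complexity $\poly(Dd\mathsf h)$ which does not contain $Y$. For each such point $a_i$, choose a deficient preimage $b_i$. We may treat each value of $e=e(b_i)$ separately.

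Let $S_i$ be a component of dimension $e$ of the fibre through $b_i$, with $b_i\in S_i$. Outside a proper analytic subset of $S_i$, every component of $S_Y$ through a point of $S_i$ contains $S_i$, and hence contains $b_i$. At such points, $S_Y$ has dimension less than $y+e$.

Choose $\lambda$ as in (A2) for all the $S_i$. Then choose the coordinates of $z\in\OO^e$ one after another, avoiding finitely many values each time. We can arrange that $\lambda^{-1}(z)$ avoids the exceptional subsets of the $S_i$, and that it meets each component of $S_Y$ in codimension $e$ or not at all. Each $a_i$ then has a preimage in $S_Y\cap\lambda^{-1}(z)$ at which this set has dimension less than $y$.

Apply Lemma~\ref{l:aux} to $S_Y\cap\lambda^{-1}(z)$, once for each dimension $e'<y$. Each time, use $e'+1$ coordinates that are algebraically independent on $Y$. The product of the resulting polynomials proves the claim.

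\step{Conclusion}
Start with $Y=\A^l$. Put $Y$ in the collection. If $\dim Y>0$, repeat the procedure with the $F'$-components of the intersection of $Y$ with the hypersurface just constructed. There are at most $l$ rounds, so the number and the complexities of the varieties obtained are $\poly(Dd\mathsf h)$. A point $b$ as in the theorem eventually reaches a variety $Y\ni\pi(b)$ which has dimension zero, or for which $b$ is not deficient.
\end{proof}

\subsubsection{Definable sets}

\begin{proof}[Proof of Theorem~\ref{A}]
First consider an existential formula, and treat its constants as parameters. Each variable either lies in $\OO$ or is the inverse of a nonzero element of $\OO$. The condition $|f|\le|g|$ says that $f=gz$ for some $z\in\OO$. The conditions $f\ne0$ and $|f|<|g|$ are open. On the domain of $\Pi$, the condition $v\ne\Pi(b)$ is also open. All occurrences of Frobenius products can be merged into one block diagonal product.

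Hence $X_c$ is a finite union of sets $\iota(\pi(U))$. Here $U$ is open in a set of the form \eqref{e:S}, the map $\pi$ is a coordinate projection, and $\iota$ inverts some coordinates that do not vanish on $\pi(U)$. The number of these sets, their complexities and their numbers of variables are computable from the formula.

The map $\iota$ preserves degrees, heights and branches of algebraic varieties. If $b\in U$ maps to a point of $X_c^{\mathrm{tran}}(d,H)$, then the variety $Y$ attached to $b$ by Theorem~\ref{C} must have dimension zero. Together, these varieties contain at most $C(d\log_qH)^\kappa$ points.

For arbitrary formulas, we use the theorem of Lipshitz and Robinson \cite[\S4]{LR}. If a complete algebraically closed valued field is expanded by a family of strictly convergent power series that is closed under Hasse derivatives, then every formula is equivalent to an existential one. For $|\alpha|<q^\ell$, the Hasse derivative $\partial^\alpha\Pi$ equals
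\[
\bigl(\partial^\alpha\Phi_\ell(T,b)\bigr)\,\Phi_\ell(T,b)^{-1}\,\Pi(b).
\]
So all Hasse derivatives of the $\Pi_{r,n}$ are existentially definable in $\Cper$. It follows that every definable family is existentially definable.
\end{proof}

\end{document}
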